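\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sh}{\mathsf h}
\newcommand{\sk}{\mathsf k}
\newcommand{\fu}{\mathfrak u}
\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title{KPZ equation from Ginzburg--Landau SDEs with non-constant hydrodynamic profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

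\begin{document}

\begin{abstract}
We derive the KPZ equation from weakly asymmetric Ginzburg--Landau SDEs on a torus of size $N$ whose initial height is an arbitrary Lipschitz function, and so may exceed the KPZ scale by a factor $N^{1/2}$. We assume that the homogenized flux has nonzero curvature on the range of initial slopes. The limit is the Cole--Hopf solution started from a measure, which is computed by a deterministic viscous Hamilton--Jacobi equation. In particular, every macroscopic profile with a unique peak, such as step data, gives the narrow wedge solution. The models have nonlinear smoothing and a general Lipschitz drift, both of which may oscillate in time on the microscopic scale. No invariant measure, entropy bound or a priori regularity is used. The key ingredients are a quantitative viscosity solution property for the interface and a second-order Boltzmann--Gibbs principle at every slope.
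\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ} on $\T=\R/\Z$ is
\begin{equation}\label{kpz}
\partial_tH=\nu\partial_x^2H+\lambda(\partial_xH)^2+\xi,
\end{equation}
where $\xi$ is space-time white noise. Its Cole--Hopf solution is $H=b^{-1}\log\cZ$, where $b=\lambda/\nu$ and
\begin{equation}\label{she}
\partial_t\cZ=\nu\partial_x^2\cZ+b\cZ\xi .
\end{equation}
Equation \eqref{she} can be started from any nonzero finite measure $\mu$, and we write $\cZ^\mu$ for the solution. A Dirac mass gives the \emph{narrow wedge}. Weak universality predicts that \eqref{kpz} describes a weakly asymmetric interface whatever its microscopic rule, and however it is prepared. This paper concerns the second half of that prediction, for the following models.

\begin{definition}
Let $\gamma=N^{-1/2}$. Let $B(x)$, $x\in\Z/N\Z$, be independent Brownian motions, extended periodically to $\Z$. With $u_t(x)=h_t(x+1)-h_t(x)$, let $h$ solve
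\begin{equation}\label{sde}
dh_t(x)=\big[A(t,u_t(x))-A(t,u_t(x-1))+\gamma F(t,u_t(x-1),u_t(x))\big]dt+dB_t(x).
\end{equation}
\end{definition}

For $A=\mathscr U'$ and $F=\mathscr U'(u)+\mathscr U'(u')$, these are the Ginzburg--Landau SDEs of \cite{Y23} with a time-independent potential, up to normalization. KPZ fluctuations have size $N^{1/2}$ and appear at time $N^2$.

Yang \cite{Y23} derived KPZ from such SDEs out of equilibrium. He assumed an initial relative entropy of at most $N^{3/4-c}$ and an a priori H\"older bound, so the hydrodynamic profile is constant. The case of a non-constant profile, which Chang and Yau \cite{CY} treated for symmetric dynamics, is raised in \cite[Section 1.1]{Y23}. It is left open there because it involves a hyperbolic equation at long times. \emph{Theorem \ref{thm} settles this case for genuinely nonlinear fluxes.}

\subsection{About non-constant profiles}
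An initial height of size $N$ must be followed with precision $o(N^{1/2})$ through three regimes.
\begin{enumerate}
\item At times of order $N$, the height solves a nonlinear viscous Hamilton--Jacobi equation, which in general the Cole--Hopf map does not linearize. This regime changes the height on the KPZ scale, so it is visible in the limit.
\item For $N\ll t\ll N^2$, the dynamics are hyperbolic, with fans and shocks. Near the peaks, viscosity still contributes $N^{1/2}$ in each dyadic range of times.
\item At times of order $N^2$, the noise matters.
\end{enumerate}

\subsection{Some of the main ideas}
\subsubsection{A viscosity solution property}
We show that smooth functions can touch the random interface only where they almost satisfy the homogenized viscous equation. The error is a power of $N$ smaller than the viscous term. Explicit barriers then carry us through regimes (1) and (2). The barriers are accurate only within logarithmic depth of the peaks, so no analysis of shocks is needed.

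\subsubsection{A Boltzmann--Gibbs principle without invariant measures}
The viscosity solution property needs estimates that hold from deterministic data, at every slope, with overwhelming probability. We obtain them by following the conditional expectation of a local function from scale to scale. The strong Feller property makes this expectation Lipschitz. We can then average it against a Gaussian field, and all but its quadratic part decays.

\section{Precise statements of the main results}

\subsection{Homogenized coefficients}
\begin{ass}
The functions $A(t,u)$ and $F(t,u,u')$ are smooth and $1$-periodic in $t$. For some $K\ge1$, we have $K^{-1}\le\partial_uA\le K$ and $|\partial_u^2A|+|\partial_uF|+|\partial_{u'}F|\le K$.
\end{ass}

Run \eqref{sde} with $\gamma=0$ and independent noises on all of $\Z$, from $h_0(x)=\rho x$. For a function $O(t,u,u')$ and an integer $t$, set
\[
\bar O_t(\rho)=\int_t^{t+1}\E\,O(s,u_s(-1),u_s(0))\,ds .
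\]

\begin{prop}\label{coef}
There is $\alpha\in(0,1)$ such that $\bar A=\lim_t\bar A_t$ and $\bar F=\lim_t\bar F_t$ exist and are locally $C^{2,\alpha}$. Moreover, $K^{-1}\le\bar A'\le K$.
\end{prop}

Put $\nu(\rho)=\bar A'(\rho)$ and $b(\rho)=\bar F''(\rho)/(2\nu(\rho))$. In \eqref{kpz} we take $\nu=\nu(0)$ and $\lambda=\bar F''(0)/2$. The homogenized equation is
\begin{equation}\label{pde}
w_t=\bar A(w_y)_y+\cH(w_y),\qquad \cH(\rho)=\bar F(\rho)-\bar F(0)-\bar F'(0)\rho .
\end{equation}

\subsection{Deriving \eqref{kpz} from \eqref{sde}}
Given constants $v_N,\Lambda_N$, define
\[
H_N(t,x)=N^{-1/2}\big(h_{N^2t}(\lfloor Nx-v_NN^2t\rfloor)-\Lambda_NN^2t\big).
\]

\begin{theorem}\label{thm}
Suppose that $\bar F''\ne0$ on $[-\rho_0,\rho_0]$, where $\rho_0>0$. There are $v_N,\Lambda_N=O(N^{-1/2})$, $\iota_0>0$ and a coupling of $B$ with $\xi$ such that the following holds.

Let $f_N$ be any $N$-periodic, $\rho_0$-Lipschitz functions on $\R$. Let $h_0$ be $N$-periodic with $\|h_0-f_N\|_\infty=o(N^{1/2})$. Let $w_N$ solve \eqref{pde} with $w_N(0,y)=N^{-1/2}f_N(N^{1/2}y)$. Fix $\iota\in(0,\iota_0)$ and define a measure on $\T$ by
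\[
\mu_N(dx)=\exp\big(b\,w_N(N^\iota,N^{1/2}x)\big)\,dx .
\]
Then $H_N-b^{-1}\log\cZ^{\mu_N}\to0$ in probability, locally uniformly on $(0,\infty)\times\T$.
\end{theorem}

The curvature condition holds for some $\rho_0$ whenever $\lambda\neq0$. It holds for all $\rho_0$ if, for example, $A$ is linear in $u$ and $F$ has positive Hessian in $(u,u')$. By conditioning, the theorem also covers random data independent of $B$. This includes local equilibrium around a profile with slopes strictly below $\rho_0$, since a random walk is within $o(N^{1/2})$ of an $o(1)$-Lipschitz function.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm}, let $f_N=N\mathfrak f(\cdot/N)$, where $b\mathfrak f$ has a unique maximum on $\T$, at $x_*$. Set $c_N=b^{-1}\log\mu_N(\T)$. Then $H_N-c_N\to b^{-1}\log\cZ^{\delta_{x_*}}$ in probability, locally uniformly on $(0,\infty)\times\T$.

Suppose moreover that $x_*=0$, and that near $0$ the function $\mathfrak f$ equals a function $w_0$ which vanishes at $0$ and is linear on each half-line (step data). Then
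\[
c_N=b^{-1}\log(MN^{-1/2})+o(1),\qquad M=\lim_{t\to\infty}\int_\R e^{bw(t,y)}dy\in(0,\infty),
\]
where $w$ solves \eqref{pde} on $\R$ from $w_0$.
\end{corollary}

We do not treat the line, non-monotone $A$, or coefficients that vary on the time scale $N^2$ as in \cite{Y23}.

\subsection{Previous literature}
\subsubsection{Derivations of KPZ}
Bertini and Giacomin \cite{BG} derived KPZ from simple exclusion. Step data were treated in \cite{ACQ}, and in \cite{DT} for exclusion with jumps of length at most three. In these models the Cole--Hopf map linearizes the hydrodynamic equation at every slope, so regime (1) presents no difficulty.

For general potentials, \cite{DGP} treats equilibrium data by the method of \cite{GJ}. After \cite{Y23}, Yang treated polynomial nonlinearities that preserve the product measures, on the line \cite{Y25} and the half-line \cite{Y26}. The latter work includes wedge-type limits, but its initial law has density at most a small power of $N$ with respect to equilibrium. Perturbations of exclusion with unknown invariant measures are studied in \cite{Y24}, and general nonlinearities with linear smoothing in \cite{HQ}. To our knowledge, no earlier derivation of KPZ starts from a non-constant profile whose hydrodynamic equation is not linearized by Cole--Hopf.

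\subsubsection{Methods}
We owe to \cite{Y23} the use of Cole--Hopf together with a local Boltzmann--Gibbs principle, and to \cite{GJ} the idea of proving such a principle scale by scale. Homogenization of the linearized dynamics goes back to \cite{NS,GOS}. Its combination with Meyers estimates and Campanato iteration follows \cite{AFK,AW,AD}. Lemma \ref{touch} is a perturbed test function argument \cite{Ev}, in the quantitative spirit of \cite{CS}. The notation $\prec$ is adapted from \cite{EKY}.

\subsection{Organization}
Section \ref{s:outline} reduces Theorem \ref{thm} to three propositions. Section \ref{s:hydro} handles regimes (1) and (2), and Section \ref{s:kpz} handles regime (3). Sections \ref{s:ew}--\ref{s:local} prove the local estimates on which both rest, as well as Proposition \ref{coef}. Section \ref{s:cor} proves Corollary \ref{cor}.

\section{Outline for the proof of Theorem \ref{thm}}\label{s:outline}

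Replacing $h$ by $-h$ if needed, we assume that $\bar F''>0$ on a compact neighborhood $J$ of $[-\rho_0,\rho_0]$. Throughout, $N$ is large.

\subsection{Conventions}
A \emph{configuration} is a function $f$ on $\Z$ whose gradient $\nabla f(x)=f(x+1)-f(x)$ is $N$-periodic. Real arguments are rounded down. We write $\nabla^-f(x)=\nabla f(x-1)$, $\Delta=\nabla^-\nabla$ and $\nabla^c=(\nabla+\nabla^-)/2$. The function $h-\rho x$ solves \eqref{sde} with the slope arguments of $A,F$ shifted by $\rho$. We call this the \emph{system at slope $\rho$}. All estimates are locally uniform in $\rho$.

\subsubsection{Linearization}
Set $a=\partial_uA(t,u_t)$. The linearization of \eqref{sde} is
\[
\partial_t\psi(x)=(a(x)+O(\gamma))\nabla\psi(x)-(a(x-1)+O(\gamma))\nabla^-\psi(x).
\]
Its kernel $p(t,x;s,y)$ is a probability in $y\in\Z$. Hence \eqref{sde} satisfies the comparison principle, also on subdomains, and it contracts the sup norm.

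The gradient $\nabla\psi$ solves the forward equation of a walk $Y$ that jumps from $x$ in each direction at rate $a(x)+O(\gamma)$. The pair $(h,Y)$ is Markov, and
\begin{equation}\label{dual}
\sum_{z>y}p(t,x;s,z)=\mathbb P(Y_t<x\mid Y_s=y,\ h).
\end{equation}
Since $Y$ is a martingale plus a drift $O(\gamma)$,
\begin{equation}\label{tail}
\sum_{|y-x|>R}p(t,x;s,y)\le Ce^{-cR^2/(R+t-s)}\qquad\text{if }t-s\le N\text{ or }R\ge C(t-s).
\end{equation}
Comparison with $h_0+B$ shows that the moments of $\|h_t-h_0\|_\infty$ are polynomial in $N$, $t$ and $\|u_0\|_\infty$. Gronwall's inequality gives
\begin{equation}\label{unit}
\sup_{n\le t\le n+1}\|h_t-h_n\|_\infty\le C\Big(1+\|u_n\|_\infty+\sup_{n\le t\le n+1}\|B_t-B_n\|_\infty\Big).
\end{equation}

\subsubsection{Good data}
For a small fixed $\theta>0$, set $\ell_0=\lceil N^\theta\rceil$, $\tau_0=\ell_0^2$ and
\[
[f]_\ell=\max_{|x-y|\le N}\frac{|f(x)-f(y)|}{(\ell+|x-y|)^{1/2}},\qquad [f]=[f]_{\ell_0}.
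\]
Let $\Xi$ depend on the noise and on the initial configuration $f$. We write $\Xi\prec Q$, or $\Xi=O_\prec(Q)$, if for all $\e,D>0$ there is $\omega>0$ such that
\[
\mathbb P(|\Xi|>N^\e Q)\le N^{-D}\quad\text{whenever }[f]\le N^\omega\text{ and }N\text{ is large},
\]
uniformly in all other parameters. For variables with polynomial moments, this is equivalent to the same bound on all $L^p$ norms. So $\prec$ passes through conditional expectations, integrals and Burkholder's inequality. We call $f$ \emph{good} if $[f]\prec1$. A quantity is \emph{negligible} if it is $\prec N^{-D}$ for every $D$. An event holds \emph{w.o.p.} if its complement has negligible probability.

\subsubsection{Frames}
A \emph{frame} at slope $\rho$ is a triple $(\nu',v,\Lambda)$ with $|\nu'-\nu(\rho)|+|v|+|\Lambda|\le C\gamma$. It determines
\[
G_t=e^{t(\nu'\Delta+v\nabla^c)},\qquad X_t=\int_0^tG_{t-s}\,dB_s .
\]
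The kernel $G_t(x,\cdot)$ has tails as in \eqref{tail} around $x+vt$. It satisfies $\|\nabla^kG_t\|_1\le C(1+t)^{-k/2}$ and $\|\nabla^kG_t\|_2^2\le C(1+t)^{-k-1/2}$. For $1\le t\le N^2$ we have $X_t\prec t^{1/4}$ and $[X_t]\prec1$.

\subsection{The three ingredients}
The first ingredient says that, at each slope, the Cole--Hopf transform almost solves a lattice version of \eqref{she}.

\begin{prop}\label{local}
There are $\theta>0$, $0<\kappa_2\le\kappa_1\le\alpha/2$ and, for each $\rho\in J$, a frame with the following property. Start the system at slope $\rho$ from $f$, and set
\[
\beta=\gamma b(\rho),\qquad Z_t=e^{\beta(h_t-\Lambda t)},\qquad z_t(x)=e^{\beta f(x+vt)}.
\]
For each fixed $c>0$, and for $N^{1/2}\le T\le N^{2-c}$ and $t\le T$,
\begin{gather}
\sup_{s\le T}\|h_s-\Lambda s-G_sf-X_s\|_\infty\prec(N^{-\kappa_2}+\gamma T^{1/4})T^{1/4},\label{gauss}\\
Z_t(x)=G_tZ_0(x)+\beta\int_0^tG_{t-s}(Z_s\,dB_s)(x)+O_\prec(N^{-\kappa_1}z_t(x)).\label{mild}
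\end{gather}
\end{prop}

We write $v(\rho),\Lambda(\rho)$ for these frames and put $v_N=v(0)$, $\Lambda_N=\Lambda(0)$. For the coupling, let
\[
\xi_N(t,y)=N^{-3/2}\xi\big(t/N^2,(y+v_Nt)/N\big),\qquad B_t(x)=\xi_N([0,t]\times[x,x+1)).
\]

\begin{prop}\label{stage3}
There is $\omega_1\in(0,1/10)$ with the following property. Let $s_N\in[0,1]\cap N^{-2}\Z$, and let $\phi_N$ be deterministic $N^{\omega_1}$-Lipschitz functions on $\T$. Start \eqref{kpz} from $\phi_N$ at time $s_N$, and start \eqref{sde} so that $H_N(s_N)=\phi_N$ at lattice points. Then, for each $\mathsf T$, the two solutions differ by $o(1)$ in probability, uniformly over lattice points and $t\in[s_N,\mathsf T]$.
\end{prop}

\begin{prop}\label{stage12}
In the setting of Theorem \ref{thm}, suppose that $h_0=f_N$. There are $s_N\to0$ and $\phi_N^\pm$ as in Proposition \ref{stage3} such that, w.o.p., $\phi_N^-\le H_N(s_N)\le\phi_N^+$ at lattice points. Moreover, the measures $(e^{b\phi_N^\pm}dx-\mu_N)/\mu_N(\T)$ tend weakly to $0$.
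\end{prop}

\begin{proof}[Proof of Theorem \ref{thm}]
By sup norm contraction we may take $h_0=f_N$. After adding a constant and passing to a subsequence, $\mu_N$ has mass one and converges weakly to some $\mu$.

We use two standard facts about \eqref{she}, which follow from the chaos expansion, Kolmogorov's criterion \cite{W} and \cite{Mu}. First, $\cZ^\mu$ is continuous and strictly positive for $t>0$. Second, if $s_n\to0$ and $\mu_n\to\mu$ weakly, then the solution started from $\mu_n$ at time $s_n$ converges to $\cZ^\mu$ in probability, locally uniformly for $t>0$.

By Proposition \ref{stage12} and comparison, $H_N$ lies between the solutions of \eqref{sde} started from $\phi_N^\pm$. By Proposition \ref{stage3} and the two facts, both of these converge to $b^{-1}\log\cZ^\mu$. So does $b^{-1}\log\cZ^{\mu_N}$.
\end{proof}

\section{Proof of Proposition \ref{stage12}: the hydrodynamic regimes}\label{s:hydro}

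\subsection{Frames at different slopes}
\begin{lemma}\label{frames}
For $|\rho|\le\rho_0$,
\[
|\Lambda(\rho)-\Lambda_N-v_N\rho-\gamma\cH(\rho)|\le\gamma N^{-\kappa_1/3}(\rho^2+\gamma^2),\qquad |v(\rho)-v_N|\le C\gamma(|\rho|+\gamma).
\]
\end{lemma}
\begin{proof}
Let $T=N^{2-\kappa_1/2}$ and $|\eta|\le2\gamma$. The solution started from $(\rho+\eta)x$ has good data both at slope $\rho$ and at slope $\rho+\eta$. Set
\[
\Xi=h_T(0)-\Lambda(\rho+\eta)T,\qquad d=T\big(\Lambda(\rho+\eta)-\Lambda(\rho)-v(\rho)\eta-\tfrac12\gamma\bar F''(\rho)\eta^2\big).
\]
By \eqref{gauss} at the two slopes, $\Xi\prec T^{1/4}$ and $\Xi+d\prec T^{1/4}$.

Fix a smooth compactly supported function $\chi$ with $\chi(y)=e^y$ on $[-1,1]$. Replacing $Z$ by $\min(Z,2z)$ in \eqref{mild} changes nothing w.o.p., and after this we can take expectations. At slope $\rho$ we have $\beta^{-1}\log G_Te^{\beta\eta\,\cdot}(0)=T(v(\rho)\eta+\beta\nu(\rho)\eta^2)+O(1)$. So the two slopes give
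\[
\E\chi(\gamma b(\rho+\eta)\Xi)=1+O_\prec(N^{-\kappa_1}),\qquad \E\chi(\gamma b(\rho)(\Xi+d))=1+O_\prec(N^{-\kappa_1}).
\]
Since $|b(\rho+\eta)-b(\rho)|\le CN^{-\alpha/2}$, it follows that $d\prec N^{1/2-\kappa_1}$.

Hence $\tilde\Lambda=\Lambda-\gamma\bar F$ is within $O_\prec(\gamma^3N^{-\kappa_1/2})$ of an affine function with slope $\tilde v(\rho)=v(\rho)-\gamma\bar F'(\rho)$ on $[\rho-2\gamma,\rho+2\gamma]$. Comparing overlapping intervals gives $\tilde v(\rho')-\tilde v(\rho)\prec\gamma^2N^{-\kappa_1/2}$ for $|\rho'-\rho|\le\gamma$. Summing twice, in steps of size at most $\gamma$, proves the lemma.
\end{proof}

\subsection{The interface as a viscosity solution}
For the rest of this section we use the coordinates
\[
\sh(t,y)=N^{-1/2}\big(h_{Nt}(x)-\Lambda_NNt\big),\qquad y=N^{-1/2}(x+v_NNt),\quad x\in\Z .
\]
Inequalities for $\sh$ refer to these \emph{grid points}. Put $\cN\phi=\phi_t-\nu(\phi_y)\phi_{yy}-\cH(\phi_y)$.

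Call $\phi$ \emph{$\sk$-regular at $(t,y)$} if $t\ge1/\sk$ and the function $\phi(t+\cdot/\sk,\,y+\cdot/\sqrt\sk)-\phi(t,y)$ has parabolic $C^{2,\alpha}$ norm at most $1$ on $[-1,0]\times[-1,1]$. In particular $\phi_y^2,|\phi_{yy}|,|\phi_t|\le\sk$ on the corresponding cylinder.

\begin{lemma}\label{touch}
For every $\delta_0\in(0,1)$ there is $\delta\in(0,1/10)$ such that, w.o.p., the following holds simultaneously for all $\phi$, all grid points $(t,y)$ with $t\le N$, and all $\sk\in[N^{-1+\delta_0},N^{1/8}]$.

Suppose that $\phi$ is $\sk$-regular at $(t,y)$, with $|\phi_y(t,y)|\le\rho_0$ and $\phi(t,y)=\sh(t,y)$. If $\sh\ge\phi$ on the corresponding cylinder, then $\cN\phi(t,y)\ge-N^{-\delta/2}\sk$. If $\sh\le\phi$ there, then $\cN\phi(t,y)\le N^{-\delta/2}\sk$.
\end{lemma}
\begin{proof}
We treat the case $\sh\ge\phi$; the other is symmetric. Set
\[
\vartheta=N^{-1/3+\delta}\sk^{-4/3},\qquad R=N^\delta\sqrt\vartheta,\qquad \mathcal E=\sk\vartheta\le N^{\delta-\delta_0/3},\qquad T=N\vartheta .
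\]
For small $\delta$ we have $N^{1/2}\le T\le N^{2-\delta_0}$. The noise over this time has size $N^{-1/2}T^{1/4}=\mathcal EN^{-3\delta/4}$ in our coordinates.

Choose $s_0\in N^{-1}\Z$ within $N^{-1}$ of $t-\vartheta$, and let $Q=[s_0,t]\times[y-R,y+R]$. On $Q$, the function $\phi$ differs from its parabolic Taylor polynomial of order two by at most $C(\sk R^2)^{1+\alpha/2}\le\mathcal EN^{-\delta}$.

Write $\rho=\phi_y(t,y)$ and $q=\phi_{yy}(t,y)$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[-\frac12,\frac12]$, and supported in $[-1,1]$. Let $\mathsf g$ be the solution of \eqref{sde}, with the same noise and in the same coordinates, started from
\begin{align*}
\mathsf g(s_0,y+y')={}&\phi(t,y)-(t-s_0)\phi_t(t,y)+\rho y'+\tfrac12qy'^2\zeta(y'/4R)\\
&-C_1\mathcal E\big(1-\zeta(2y'/R)\big)-2\mathcal EN^{-\delta}.
\end{align*}
Here $C_1$ is a large constant, and the two terms with $\zeta$ are extended periodically. At slope $\rho$ this datum has $[f]\le N^{3\delta}$. So for small $\delta$ the left side of \eqref{gauss} is at most $T^{1/4}$ w.o.p. Rounding $y,\rho,q,\sk$ to a fine grid changes the datum on $Q$ by at most $N^{-10}$, so a union bound makes the estimate simultaneous.

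Apply \eqref{gauss} and Lemma \ref{frames}, using $\rho^2+\gamma^2\le2\sk$. The drift of the frame displaces the quadratic term by at most $C\sqrt\sk\,\vartheta$, which costs $C\mathcal E^{3/2}N^\delta$. We obtain, on $Q$,
\[
(\mathsf g-\phi)(s,y+y')=-(s-s_0)\,\cN\phi(t,y)-C_1\mathcal E\,\tilde\zeta(s,y')+O(\mathcal EN^{-2\delta/3}).
\]
Here $\tilde\zeta$ is the heat evolution of $1-\zeta(2y'/R)$. It is negligible at $y'=0$, and is at least $1/2$ for $3R/4\le|y'|\le R$.

Since $|\cN\phi|\le C\sk$, we get $\mathsf g\le\phi\le\sh$ in these two lateral strips if $C_1$ is large. The same holds at time $s_0$. By comparison in $Q$, we have $\mathsf g(t,y)\le\sh(t,y)=\phi(t,y)$. The last display at $(t,y)$ now gives the claim.
\end{proof}

\subsection{Barriers}
Take $\delta_0=\omega_1/2$, let $\delta$ come from Lemma \ref{touch}, and set $\iota_0=\delta/10$. Put
\[
t_*=N^{-\delta/10},\qquad t_0=N^\iota,\qquad t_2=\lfloor N^{1-\delta_0}\rfloor,\qquad w=w_N .
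\]
We work on the event of Lemma \ref{touch}. Each barrier below is established by considering the first time that it touches $\sh$.

The maximum principle gives $|w_y|\le\rho_0$ and $|w(t)-w(0)|\le C(t+\sqrt t)$. The De Giorgi--Nash estimate for $w_y$ and the Schauder estimate for $w$ \cite{LSU} show that $w$ is $C/\min(t,1)$-regular at time $t$, after decreasing $\alpha$ in the definition of regularity if necessary. The function $m=\bar A(w_y)_y$ satisfies
\[
m_t=(\nu m_y)_y+\cH'm_y+\nu^{-1}\cH''m^2,
\]
with coefficients evaluated at $w_y$. The maximum principle (after smoothing the coefficients) gives Oleinik's bound $w_{yy}\ge-C/t$. Comparing $\max w(t)$ with the tangent parabola at $y$, we deduce
\begin{equation}\label{grad}
w_y(t,y)^2\le Ct^{-1}\big(\max w(t)-w(t,y)\big).
\end{equation}
Add a constant to the data so that $\max w(t_0)=0$.

\subsubsection*{Step 1: the viscous regime}
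Compare $h$ with the solution from flat data using \eqref{tail}, and apply \eqref{gauss} to the latter. This gives $|\sh-w|\le CN^{-\delta/20}$ for $t\le t_*$, w.o.p. The functions $w\pm(N^{-\delta/30}+N^{-\delta/4}t)$ have $\cN=\pm N^{-\delta/4}$, and they are $C/t_*$-regular for $t\ge t_*$. So they cannot touch $\sh$, and
\begin{equation}\label{early}
|\sh-w|\le2N^{-\delta/30}\qquad\text{for }t\le t_0+1 .
\end{equation}

\subsubsection*{Step 2: a crude lower bound}
We claim that for all $y_0\in\R$ and $t_0\le t\le t_2$,
\begin{equation}\label{crude}
\sh(t,y)\ge w(t_0,y_0)-C\frac{(y-y_0)^2}{1+t-t_0}-C\log N .
\end{equation}
With $\sigma=1+t-t_0$, consider
\[
\phi=w(t_0,y_0)-\rho_0\Big(\sqrt{(y-y_0)^2+m_0^2\sigma^2}-m_0\sigma\Big)-C_2(1+\log\sigma).
\]
Then $|\phi_y|\le\rho_0$, $\phi_t\le m_0\rho_0^{-1}\phi_y^2-C_2/\sigma$ and $\phi_{yy}\ge-\rho_0/(m_0\sigma)$. We have $\cH(\rho)\ge c\rho^2$ on $[-\rho_0,\rho_0]$. So for $m_0$ small and $C_2$ large, $\cN\phi\le-c(\phi_y^2+1/\sigma)$.

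Also $|\phi_{yt}|\le C|\phi_y|/\sigma$ and $|\phi_{tt}|\le C(\phi_y^2+1/\sigma)/\sigma$, and the third derivatives are $O(\sigma^{-2})$. Hence $\phi$ is $C(\phi_y^2+1/\sigma)$-regular for $t\ge t_0+1$. For $t_0\le t\le t_0+1$, we have $\phi<\sh$ by \eqref{early} and the Lipschitz bound on $w$. Thus $\phi$ never touches $\sh$, which gives \eqref{crude}.

\subsubsection*{Step 3: accurate barriers}
Now let $\sigma=t-t_0+\sqrt{t_0}$ and $S(t)=e^{\sigma\nu\partial_y^2}e^{bw(t_0)}\le1$. Splitting the Gaussian integral at distance $C\sqrt{\sigma\log N}$ gives
\begin{equation}\label{Sder}
|\partial_y^kS|\le C_k(\sigma^{-1}\log N)^{k/2}(S+N^{-3}).
\end{equation}
By \eqref{grad}, $|w(t_0)|^{1/2}$ is $Ct_0^{-1/2}$-Lipschitz. Treating separately the points where $|w(t_0)|$ is below or above $\log^2N$, we get
\begin{equation}\label{Sinit}
S(t,y)=e^{bw(t_0,y)}\big(1+O(t_0^{-1/5})\big)+O(N^{-10})\qquad\text{for }t_0\le t\le t_0+1 .
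\end{equation}
Set $g(t)=N^{-\alpha\iota/100}\log(2+(t-t_0)/t_*)$, and define
\[
\phi^+=b^{-1}\log(S+N^{-1})+g,\qquad \phi^-=b^{-1}\big(\log S-(NS)^{-1}\big)-g .
\]
We claim that $\phi^-\le\sh\le\phi^+$ for $t_0\le t\le t_2$.

First we locate possible touching points of $\phi^-$. If $S(t,y)<N^{-3}$, then $\phi^-\le-N^2/b$, while $\sh\ge-CN$ by \eqref{crude}. If $S(t,y)\ge N^{-3}$, there is $y_0$ with $S(t_0,y_0)\ge N^{-4}$ and $(y-y_0)^2\le C(t-t_0)\log N$. Then \eqref{Sinit} and \eqref{crude} give $\sh(t,y)\ge-C\log N$. So $\phi^-<\sh$ except possibly where $(NS)^{-1}\le C\log N$. Together with \eqref{early}, \eqref{Sinit} and $|w_t|\le C$, this gives $\phi^-<\sh<\phi^+$ for $t\le t_0+t_*$.

At a later touching point of either barrier, \eqref{Sder} shows that the barrier is $\sk$-regular with $\sk=(\log N)^C/(t-t_0)$. It also gives $\phi_y^2+|\phi_{yy}|\le(\log N)^C/\sigma$. Let $\cN_0\phi=\phi_t-\nu\phi_{yy}-\lambda\phi_y^2$. A direct computation gives
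\[
\cN_0\phi^+=g',\qquad \cN_0\phi^-=-g'-\frac{\nu}{b}\,\frac{S_y^2}{N^2S^4}\le-g'.
\]
Moreover, $|\cN\phi^\pm-\cN_0\phi^\pm|\le(\log N)^C\sigma^{-1-\alpha/2}$. Since $\sigma\ge\max(\sqrt{t_0},t-t_0)$, both this error and $N^{-\delta/2}\sk$ are $o(g')$. This contradicts Lemma \ref{touch} and proves the claim.

\subsubsection*{Step 4: conclusion}
By \eqref{crude} with $w(t_0,y_0)=0$, we have $\sh(t_2)\ge-C_3N^{\delta_0}$. Take $s_N=t_2/N$ and
\[
\phi_N^+(x)=\phi^+(t_2,N^{1/2}x),\qquad \phi_N^-(x)=\max\big(\phi^-(t_2,N^{1/2}x),\,-C_3N^{\delta_0}\big).
\]
Where the maximum is attained by $\phi^-$, we have $(NS)^{-1}\le CN^{\delta_0}$. So \eqref{Sder} shows that both functions are $N^{2\delta_0}$-Lipschitz.

Finally, $g=o(1)$ and $0\le S-Se^{-1/(NS)}\le N^{-1}$, while $\mu_N(\T)\ge cN^{-1/2}$. Thus $e^{b\phi_N^\pm}$ is within $o(\mu_N(\T))$ of $S(t_2,N^{1/2}\cdot)$ in $L^1(\T)$. The latter is the heat flow of $\mu_N$ at a time $o(1)$. This proves Proposition \ref{stage12}.\qed

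\section{Proof of Proposition \ref{stage3}: the KPZ regime}\label{s:kpz}

We work at slope $0$ and set $T=\lfloor N^{2-\kappa_1/4}\rfloor$. If $H$ solves \eqref{kpz}, then $U_t(y)=\exp\big(bH(t/N^2,(y+vt)/N)\big)$ solves
\[
\partial_tU=\nu\partial_y^2U+v\partial_yU+\beta U\xi_N .
\]

\subsection{One step}
Start $h$ from $f$ and $U$ from $e^{\beta f}$, where $f$ is continuous and periodic with $|f(y)-f(y')|\le N^\omega(1+|y-y'|)^{1/2}$. We use $\prec$ for this class of data, and claim that
\begin{equation}\label{onestep}
\sup_{t\le T}\|\log Z_t-\log U_t\|_\infty\prec\gamma T^{1/4},\qquad \|\log Z_T-\log U_T\|_\infty\prec N^{-\kappa_1}.
\end{equation}
With $d=|y-x-v(t-s)|$, the ratio $z_s(y)/z_t(x)$ is at most $\exp(C\gamma N^\omega(1+d)^{1/2})$. This factor is absorbed by the tails of the heat kernels. So the usual moment bounds for \eqref{she} hold relative to $z$:
\[
\sup_{t\le T}\|U_t/z_t-1\|_\infty\prec\gamma T^{1/4},\qquad |U_t(y)-U_t(y')|\prec\gamma z_t(y)\quad\text{for }|y-y'|\le1 .
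\]
By \eqref{gauss}, $Z$ satisfies the first of these bounds too. This proves the first half of \eqref{onestep}.

Let $g_t$ be the kernel of $\nu\partial_y^2+v\partial_y$. Fourier inversion gives
\[
|G_t(x,\lfloor y\rfloor)-g_t(x,y)|\le C(t^{-1}+\gamma t^{-1/2})\qquad(t\ge1).
\]
Hence $\int_0^T\!\int|G_t-g_t|^2\prec1$ and $G_tU_0-g_tU_0\prec\gamma z_t$. It follows that $U$ satisfies \eqref{mild} with error $O_\prec(\gamma z_t)$. Subtracting,
\[
Z_t-U_t=\beta\int_0^tG_{t-s}\big((Z_s-U_s)\,dB_s\big)+O_\prec(N^{-\kappa_1}z_t).
\]
By Burkholder's inequality (with $Z$ truncated at $2z$), a bound $Z-U\prec Qz$ improves to $Z-U\prec(\gamma T^{1/4}Q+N^{-\kappa_1})z$. Since $\gamma T^{1/4}\le N^{-\kappa_1/16}$, finitely many iterations give the second half of \eqref{onestep}.

\subsection{Summing the steps}
Let $H$ start from $\phi_N$, and put $k=N^{\omega_1}$. The increments of $H$ lie between those of the solutions started from $\pm kx$; this is the maximum principle for the Burgers equation with mollified noise. By Galilean invariance, these two solutions are, in law, shifts of the flat solution plus affine functions. Hence
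\[
|H(t,x)-H(t,x')|\le k|x-x'|+\mathcal C|x-x'|^{1/2-\omega_1/2}
\]
for $t\le\mathsf T$ and $|x-x'|\le1$, where $\mathcal C$ is tight. So with probability tending to one, $\beta^{-1}\log U_t$ lies in the class above with $\omega=2\omega_1$ at all times. Choose $\omega_1$ so that \eqref{onestep} holds for this class with a loss of $N^{\kappa_1/20}$ and failure probability $N^{-1}$.

At multiples of $T$ after the starting time, restart \eqref{sde} from $\beta^{-1}\log U$ and apply \eqref{onestep}. By sup norm contraction, the errors at the $O(N^{\kappa_1/4})$ restart times add up to $o(1)$. The first half of \eqref{onestep} covers the intermediate times.\qed

\section{Gaussian fluctuations for the symmetric dynamics}\label{s:ew}

We now begin the proof of Proposition \ref{local}. In this section $\gamma=0$, we fix a slope, and all times are at most $2N^{1/4}$. By \eqref{tail}, the periodicity of the noise has a negligible effect. Let $V_t(f)=\E Y_t^2/(2t)$, where $h_0=f$ and $Y_0=0$.

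\begin{lemma}\label{ew}
There is $\kappa\in(0,1/10)$, depending only on $K$, with the following property. For the system on $\Z$, the quantity $V_t(0)$ converges to some $\nu\in[K^{-1},K]$, uniformly in the slope. With $G_t=e^{t\nu\Delta}$, for $\tau_0\le t\le 2N^{1/4}$,
\[
\|h_t-G_tf-X_t\|_\infty\prec t^{1/4-\kappa}.
\]
For all $t\le2N^{1/4}$, we also have $\|h_t-f\|_\infty\prec(\tau_0+t)^{1/4}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a priori bounds.} For two independent copies of $Y$ in the same environment, the difference is a time change of simple random walk, with speed bounded above and below. Let $q_s$ be the law of $Y_s$ given $h$. Bounding the time that the copies spend together gives $\int_0^\tau\|q_s\|_2^2\,ds\le C\sqrt\tau$.

Next, $\nabla_yp(t,x;s,\cdot)$ is the difference of the laws of two such walks in the time-reversed environment, started at neighboring sites. Coupling them when they meet gives
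\begin{equation}\label{tv}
\|p(t,x;s,\cdot)\|_\infty\le\|\nabla_yp(t,x;s,\cdot)\|_1\le C(1+t-s)^{-1/2}.
\end{equation}
The Clark--Ocone formula reads
\begin{equation}\label{co}
h_t(x)-\E h_t(x)=\int_0^t\sum_y\E[p(t,x;s,y)\mid\mathcal F_s]\,dB_s(y).
\end{equation}
The solution $h^0$ from flat data has mean zero, since the drift is a gradient. So $h^0_t\prec(1+t)^{1/4}$. Differentiating along the segment from $0$ to $f$ and using \eqref{tail}, we get
\begin{equation}\label{apriori}
\|h_t-f\|_\infty\prec(1+[f]_\ell)\ell^{1/2}\qquad\text{for }t\le2\ell^2 .
\end{equation}
In \eqref{apriori} and in Steps 2 and 3, $\ell$ is at least a power of $N$, and the bounds hold for all $f$ with $[f]_\ell\le N$.

\emph{Step 2: the variance depends little on the data.} We claim that for some $c>0$, with $\ell=\sqrt\tau$,
\begin{equation}\label{insens}
|V_\tau(f)-V_\tau(0)|\prec\big((1+[f]_\ell^2)/\ell\big)^{c}.
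\end{equation}
Let $R=\ell\log^2N$. By \eqref{tail}, we may assume that $f(0)=0$, that $f$ is periodic, and that it vanishes outside $[-4R,4R]$ in each period. The energy estimate for $h-h^0$ and the bound on $\partial_u^2A$ give $\|a-a^0\|_{L^2}^2\le C[f]_\ell^2R^2$. Here $a^0$ is the coefficient for $h^0$, and the norm is over $[0,\tau]$ times one period.

Let $\psi$ solve $\partial_s\psi+a^0\Delta\psi=0$ with $\psi_\tau(y)=y^2\zeta(y/R)$, where $\zeta$ is as in Lemma \ref{touch}. We use maximal regularity \cite{La}: if $\partial_s\varphi=K\Delta\varphi+g$ with $\varphi_0=0$, then $\|K\Delta\varphi\|_{L^r}\le C_r\|g\|_{L^r}$ for $1<r<\infty$, uniformly in the time interval. As $C_2\le1$, interpolation gives $r>2$ with $C_r(1-K^{-2})<1$. Apply this to $\psi-\psi_\tau$, with time reversed, and absorb the term $(a^0-K)\Delta(\psi-\psi_\tau)$. We get $\|\Delta\psi\|_{L^r}\le C(\tau R)^{1/r}$.

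Up to negligible errors, $2\tau(V_\tau(f)-V_\tau(0))=\E\int_0^\tau\sum_yq_s(a-a^0)\Delta\psi\,ds$. Set $c=1/2-1/r$. Since $a-a^0$ is bounded, H\"older's inequality bounds the right side by
\[
C\tau^{1/4}([f]_\ell^2R^2)^{c}(\tau R)^{1/r}\prec\tau([f]_\ell^2/\ell)^{c}.
\]
This proves \eqref{insens}.

\emph{Step 3: central limit theorem.} Let $t=\ell^2$, $[f]_\ell\le\ell^{1/10}$ and $\tau=\lfloor t^{9/10}\rfloor$. By \eqref{apriori}, $[h_s]_{\sqrt\tau}\prec\ell^{3/20}$ for $s\le2t$. Split time into blocks of length $\tau$ with integer endpoints. By \eqref{insens} and the Markov property, each increment of the martingale $Y$ has conditional variance $2\tau(V_\tau(0)+O(t^{-c}))$ w.o.p., for a new $c>0$.

Taking $f=0$ and $N=\lceil t^5\rceil$ shows that $|V_{t'}(0)-V_t(0)|\le Ct^{-c}$ for $t\le t'\le2t$. Hence $V_t(0)=\nu+O(t^{-c})$.

The increments have conditional third moments $O(\tau^{3/2})$. So Lindeberg's replacement argument shows that the law of $Y_t$ is within $O(t^{-c})$ of $G_t(0,\cdot)$ in Kolmogorov distance, for a smaller $c$. This holds for any real starting time, as the incomplete blocks are too short to matter. Combining it with \eqref{dual}, \eqref{tv} and summation by parts,
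\begin{equation}\label{annealed}
\|\E p(t,x;0,\cdot)-G_t(x,\cdot)\|_2^2\le Ct^{-1/2-c}.
\end{equation}

\emph{Step 4: conclusion.} Let $f$ be good. Differentiating along the segment from $0$ to $f$, and using \eqref{annealed} and \eqref{tail}, we get $\E h_t-G_tf\prec t^{1/4-c/2}$.

Now subtract $X_t(x)$ from \eqref{co}. If $t-s\ge t^{9/10}$, then $[h_s]_{\sqrt{t-s}}\prec t^{1/40}$ by \eqref{apriori}, so \eqref{annealed} applies from time $s$. For the remaining $s$ we use \eqref{tv}. The quadratic variation is therefore $\prec t^{1/2-c}+t^{9/20}$. This proves the first bound, and the second follows from \eqref{apriori}.
\end{proof}

Section \ref{s:local} shows that this $\nu$ equals $\bar A'(\rho)$. Until then, frames refer to the $\nu$ of Lemma \ref{ew}.

\section{Renormalization of local functions}\label{s:rg}

In this section $\gamma\in\{0,N^{-1/2}\}$ and $\beta=\gamma b$ for a bounded $b\neq0$. When $\gamma=0$, expressions with $\beta^{-1}$ are read as limits. Say that $\mathbf G(T,r)$ holds in a given frame if
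\begin{equation}\label{G}
\|h_t-\Lambda t-G_tf-X_t\|_\infty\prec r\,t^{1/4}\qquad\text{for all integers }\tau_0\le t\le T .
\end{equation}
By comparison, the solutions with $\gamma=N^{-1/2}$ and $\gamma=0$ differ by $O_\prec(\gamma t(\tau_0+t)^{1/4})$ for $t\le2N^{1/4}$. So the bounds of Lemma \ref{ew} hold for both values of $\gamma$, in every frame. In particular, $\mathbf G(N^{1/4},\tau_0^{-\kappa})$ holds.

\subsection{Consequences of $\mathbf G$}
\begin{lemma}\label{extend}
Suppose that $\mathbf G(T,r)$ holds, where $T\ge4\tau_0$. Let $M\ge1$ satisfy $Mr\le N^{-c}$ and $MT\le N^2$. Then $[h_t]\prec1$ for all integers $t\le MT$, and $\mathbf G(MT,Mr)$ holds.
\end{lemma}
\begin{proof}
For $t<\tau_0$ use Lemma \ref{ew}. Otherwise, choose integers $0=s_0<\dots<s_k=t$ with $k\le C(M+\log N)$ and
\[
\tau_0\le s_j-s_{j-1}\le\min\big(T,\,4(\tau_0+t-s_j)\big).
\]
Let $R_j$ be the error in \eqref{G} for the process restarted at $s_{j-1}$ and observed at $s_j$. The total error at time $t$ is $\sum_jG_{t-s_j}R_j$.

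Choose $\omega$ so that, outside an event of probability $N^{-D}$, we have $\|R_j\|_\infty\le N^{c/2}r(s_j-s_{j-1})^{1/4}$ whenever $[h_{s_{j-1}}]\le N^\omega$, for all such intervals at once. Note that $[G_s\phi]\le C(\tau_0+s)^{-1/4}\|\phi\|_\infty$ and $[G_tf]\le[f]$. If $[f]\le N^\omega/3$, induction on $t$ gives
\[
[h_t]\le[f]+[X_t]+CkN^{c/2}r\le N^\omega .
\]
So $[h_t]\prec1$. Summing $\|R_j\|_\infty\prec rt^{1/4}$ gives the second claim.
\end{proof}

For the rest of this section, assume $\mathbf G(T,N^{-c})$ for some $c>0$ and $T\le N^{2-c}$.

\begin{lemma}[Locality]\label{loc}
For every fixed $\e>0$ and every $t\le T+1$, the expected mass of $p(t,x;0,\cdot)$ at distance more than $N^\e(1+\sqrt t)$ from $x+vt$ is negligible.
\end{lemma}
\begin{proof}
We may take $\e$ small compared with $c$. For $t\le N$, use \eqref{tail}. We pass from all times up to $\tau=\lfloor tN^{-\e}\rfloor$ to time $t$, which needs to be done only boundedly many times.

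Gaussian integration by parts and \eqref{G} give
\[
\int_0^\tau\|\E p(\tau,x;s,\cdot)-G_{\tau-s}(x,\cdot)\|_2^2\,ds\prec N^{-2c}\sqrt\tau,
\]
where the kernels are periodized. Choose $s\le\tau N^{-2\e}$ at which the integrand is at most its average over that range. By Cauchy--Schwarz, $\E p(\tau,x;s,\cdot)$ has mass $1-O_\prec(N^{\e-c})$ within $\sqrt\tau\log N$ of $x+v(\tau-s)$, modulo $N$. By induction, the further displacement from time $s$ to time $0$ is $vs+O(\sqrt\tau)$ w.o.p. The induction hypothesis at time $\tau$ removes the ambiguity modulo $N$.

Translate this by \eqref{dual}. From good data, $|Y_\tau-Y_0+v\tau|\le3\sqrt\tau\log N$ except with probability $N^{2\e-c}$. It is also at most $2N^\e\sqrt\tau$ w.o.p., by induction. Apply both bounds to the $O(N^\e)$ successive blocks of length $\tau$, using the Markov property and Lemma \ref{extend}. Outside an event of probability $N^{-D}$, at most $C_D$ blocks violate the first bound. So
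\[
|Y_t-Y_0+vt|\le CN^\e\sqrt\tau\log N+C_DN^\e\sqrt\tau\le\tfrac12N^\e\sqrt t .
\]
By \eqref{dual}, this completes the induction.
\end{proof}

\subsection{One renormalization step}
An \emph{observable} is a smooth function $O(t,u,u')$ that is $1$-periodic in $t$. We write $O_s(x)=O(s,u_s(x-1),u_s(x))$, and we put $\fu=(e^{\beta u'}-1)/\beta$. By Lemma \ref{extend} and \eqref{unit}, $|u_s|\prec\ell_0^{1/2}$. So we may smoothly truncate the slope arguments at level $\ell_0$, which changes nothing w.o.p. The observables that we start from are then bounded, along with their gradients, by $C\ell_0^2$.

With $\chi$ as in Lemma \ref{frames}, define for integers $t$
\[
\Psi_t^O(f)=\int_t^{t+1}\E_f\big[\chi\big(\beta(h_s(0)-\E_fh_t(0))\big)\,O_s(0)\big]\,ds .
\]
This depends only on $\nabla f$, and not on the frame. We write $\|O\|_t\prec Q$ if $\Psi^O_t(f)\prec Q$. All such $Q$ will lie between $N^{-C}$ and $N^C$.

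By \eqref{G} and \eqref{unit}, the argument of $\chi$ is $\prec\gamma t^{1/4}$. So the weight factors over time intervals w.o.p., and the Markov property gives
\begin{equation}\label{markov}
\Psi^O_{t+s}(f)=\E_f\Psi_t^O(h_s)+O_\prec\big(\gamma(t+s)^{1/4}Q\big)\qquad\text{if }\|O\|_t\prec Q,\ t\ge\tau_0 .
\end{equation}
In particular, a bound on $\|O\|_t$ persists at later times.

Call a pair of integers $\tau<t=L^2\tau\le T$ a \emph{step} if
\begin{itemize}
\item $\tau\ge\tau_0^2$, $2\le L\le\tau^{1/12}$ and $\gamma t^{1/4}\le L^{-2}$;
\item the bound in \eqref{G} holds with $r=L^{-2}$ at times in $[t/2,t]$.
\end{itemize}
Any two times in $[\tau_0^2,T]$ whose ratio is at least a power of $N$ are joined by boundedly many steps. Set $\bar u=\nabla G_tf(0)$. For good $f$ and $s\ge\tau_0$, we have $\nabla^kG_sf\prec s^{1/4-k/2}$ for $k=1,2$.

\begin{lemma}\label{rg}
Suppose that $(\tau,t)$ is a step and $\|O\|_\tau\prec Q$. Then there is a polynomial $\pi(\eta)=c_0+c_1\eta+c_2\eta^2$, with $c_k\prec Q\tau^{k/4}$, such that
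\[
\Psi_t^O(f)=\pi(\bar u)+O_\prec(QL^{-3/2}).
\]
\end{lemma}
\begin{proof}
Fix a small $\e>0$. Let $I$ be the interval of radius $10N^\e\sqrt\tau$ around $x_0=\lfloor2v\tau\rfloor$. We first show that for good $f,f'$,
\begin{equation}\label{lip}
|\Psi_{2\tau}^O(f)-\Psi_{2\tau}^O(f')|\prec N^\e Q\big(L^{-2}+\tau^{-1/4}\osc_I(f-f')\big).
\end{equation}
Assume $f(x_0)=f'(x_0)$. Let $\phi$ be $f'-f$ times a smooth cutoff that is supported in $I$ and equals $1$ on its middle half, extended periodically. Then $f+\phi$ is good. Differentiating along the segment from $f+\phi$ to $f'$, Lemma \ref{loc} shows that $\Psi^O_{2\tau}(f+\phi)-\Psi^O_{2\tau}(f')$ is negligible.

By \eqref{markov}, it remains to differentiate $\E\Psi^O_\tau(h_\tau)$ along the segment from $f$ to $f+\phi$. Let $\psi_s$ be the linearized solution started from $\phi$. By the Bismut--Elworthy--Li formula \cite{EL}, the derivative is
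\[
\tau^{-1}\,\E\Big[\Psi_\tau^O(h_\tau)\int_0^\tau\sum_{x\in\Z/N\Z}\psi_s(x)\,dB_s(x)\Big].
\]
We have $|\psi_s|\le\|\phi\|_\infty$, so Lemma \ref{loc} gives $\E\|\psi_s\|_2^2\le C|I|\,\|\phi\|_\infty^2$. Cauchy--Schwarz now proves \eqref{lip}.

Let $s=t-2\tau$. Let $\varphi$ be a smooth periodic cutoff of $x-x_0$, equal to $x-x_0$ on $I$ and supported in the doubled interval. By \eqref{G} and the bound on $\nabla^2G_sf$,
\[
\osc_I(h_s-X_s-\bar u\varphi)\prec L^{-2}t^{1/4}+N^{2\e}\tau t^{-3/4}\le2N^{2\e}\tau^{1/4}L^{-3/2}.
\]
So \eqref{markov} and \eqref{lip} give
\[
\Psi_t^O(f)=\Phi(\bar u)+O_\prec(N^{3\e}QL^{-3/2}),\qquad \Phi(\eta)=\E\Psi^O_{2\tau}(\eta\varphi+X_s).
\]
The Fourier mode $k\in[-\pi,\pi]$ of $X_s$ has variance at least $c\min(s,k^{-2})$. Hence the squared Cameron--Martin norm of $\varphi$ is at most $C(\|\nabla\varphi\|_2^2+s^{-1}\|\varphi\|_2^2)\le CN^{3\e}\sqrt\tau$. The Cameron--Martin formula gives $\Phi^{(k)}(\eta)\prec N^{C\e}Q\tau^{k/4}$ for $k\le3$ and $\eta\prec\tau^{-1/4}$. Since $\bar u\prec\tau^{-1/4}L^{-1/2}$, Taylor's theorem gives the lemma up to factors $N^{C\e}$.

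To make $\pi$ independent of $\e$, define it by interpolating $\Psi_t^O$ at three fixed good data with $\bar u=0,\pm t^{-1/4}$. It then agrees with each of the Taylor polynomials within the stated errors.
\end{proof}

\begin{lemma}\label{contract}
For $\tau_0^4\le t\le T$, we have $\|\fu\|_t\prec t^{-1/4}$. If $\tau\ge\tau_0^4$ in Lemma \ref{rg}, then
\begin{equation}\label{ope}
\Psi_t^{O-c_0-c_1\fu}(f)=c_2\bar u^2+O_\prec(QL^{-3/2}).
\end{equation}
In particular, $\|O-c_0\|_t\prec QL^{-1/2}$ and $\|O-c_0-c_1\fu\|_t\prec QL^{-1}$.
\end{lemma}
\begin{proof}
Let $(\tau,t)$ be a step, and suppose that $\|\fu\|_\tau\prec Q'$. Put $\ell=\lfloor\sqrt\tau\rfloor$. By Lemma \ref{rg}, the values $\Psi_t^\fu(f(x+\cdot))$ for $0\le x<\ell$ agree up to $O_\prec(Q'L^{-3/2})$. Centering all their weights at $\E h_t(0)$ multiplies them by $1+O_\prec(L^{-2})$.

Since $\beta e^{\beta h_s}\fu_s=\nabla e^{\beta h_s}$, their average then telescopes. Expanding the exponential and using \eqref{unit}, it equals
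\[
\ell^{-1}\E[h_t(\ell)-h_t(0)]+O_\prec\big(\ell^{-1}(\gamma t^{1/2}+\ell_0^{1/2})\big).
\]
By \eqref{G} and the definition of a step, we conclude that
\begin{equation}\label{uexp}
\Psi_t^\fu(f)=\bar u+O_\prec\big((Q'+\tau^{-1/4})L^{-3/2}\big).
\end{equation}
Iterating from the trivial bound $\|\fu\|_{\tau_0^2}\prec\ell_0$ gives $\|\fu\|_t\prec t^{-1/4}(1+\tau_0^2t^{-1/2})$. This is the first claim. For \eqref{ope}, combine Lemma \ref{rg}, the bound $\Psi_t^1=1+O_\prec(L^{-2})$, and \eqref{uexp} with $Q'=\tau^{-1/4}$.
\end{proof}

\section{Proofs of Propositions \ref{coef} and \ref{local}}\label{s:local}

Set $t_1=\lfloor N^{1/40}\rfloor$. We take $\theta$ small in terms of $\kappa$.

\subsection{Proof of Proposition \ref{coef}}
Let $\gamma=0$, so that $\fu=u'$. Work at slope $\rho$, and let $O$ be $A$, $F$ or $uA$. Start from $\|O\|_{\tau_0^4}\prec\ell_0^2$ and iterate Lemma \ref{contract}. After subtracting an affine function of $\fu$, we get the bound $\ell_0^6\tau^{-1/2}$ at time $\tau\approx t_1^{1-\kappa}$. By Lemma \ref{ew}, $(\tau,t_1)$ is a step with $L\approx t_1^{\kappa/2}$. So there are $c_0,c_1$ and $c_2\prec\ell_0^6$ with
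\begin{equation}\label{ope0}
\Psi_{t_1}^{O-c_0-c_1\fu}(f)=c_2\bar u^2+O_\prec\big(\ell_0^6\,t_1^{-1/2-\kappa/4}\big).
\end{equation}
Put $\eta_1=t_1^{-1/4}$ and $\Pi_\rho(\eta)=c_0+c_1\eta+c_2\eta^2$. For $|\eta|\le\eta_1$, the datum $\eta x$ is good once it is cut off at distance $\sqrt{t_1}\log^2N$. By \eqref{tail}, the cutoff has a negligible effect. The mean slope is conserved, so \eqref{ope0} gives
\begin{equation}\label{poly}
|\bar O_{t_1}(\rho+\eta)-\Pi_\rho(\eta)|\le\eta_1^{2+\kappa/2}\qquad(|\eta|\le\eta_1).
\end{equation}
Using \eqref{markov} with flat data, $\bar O_t(\rho)=c_0+O_\prec(\ell_0^6\eta_1^2)$ for $t_1\le t\le2t_1$. Both $N$ and the small exponent $\theta$ are arbitrary here. Hence $\bar O$ exists, and $|\bar O_{t_1}-\bar O|\le C_\e\eta_1^{2-\e}$ for every $\e>0$.

Chaining \eqref{poly} along overlapping intervals extends it to $|\eta|\le j\eta_1$, at the cost of a factor $Cj^3$. Take $j=\eta_1^{-\kappa/10}$, $\eta_2=j\eta_1$ and $\alpha=\kappa/10$. We get
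\[
|\bar O(\rho+\eta)-\Pi_\rho(\eta)|\le C\eta_2^{2+\alpha}\qquad(|\eta|\le\eta_2).
\]
This holds locally uniformly in $\rho$, along a sequence of scales with bounded ratios. By Campanato's characterization of H\"older spaces, $\bar O$ is locally $C^{2,\alpha}$, and
\begin{equation}\label{taylor}
|c_k-\bar O^{(k)}(\rho)/k!|\le C\eta_2^{2+\alpha-k}\qquad(k=0,1,2).
\end{equation}
For the system on $\Z$ started from $\rho x$, translation invariance gives $\partial_\rho\E A(s,u_s(0))=\E\,a(s,Y_s)$. The time average of the right side over $[0,t]$ is $V_t(0)$. So $\bar A'(\rho)$ is the constant $\nu$ of Lemma \ref{ew}.\qed

\smallskip
We record one more identity. In the system at slope $\rho$, start from $\eta x$. Then $\frac{d}{dt}\E h_t(0)^2=1-2\E[(u_t-\eta)A]$, while $\E h_t(0)^2=O(\sqrt t)$. Averaging in time gives
\begin{equation}\label{uA}
\overline{uA}(\eta)=\eta\bar A(\rho+\eta)+\tfrac12 .
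\end{equation}

\subsection{The Cole--Hopf equation}
Now let $\gamma=N^{-1/2}$, $\rho\in J$ and $b=b(\rho)$. Subtracting a constant from $F$, we assume that $\bar F(\rho)=0$. Define
\[
O_F=F-\gamma^{-1}(1-e^{-\beta u})A(t,u)+\tfrac b2,\qquad \hat O_F=O_F-c_0-c_1\fu,\qquad \hat O_A=A(t,u')-\nu\fu-a_0 .
\]
The constants $a_0,c_0,c_1$ determine the frame
\begin{equation}\label{frame}
\nu'=\nu+\tfrac12(\gamma c_1-\beta a_0),\qquad v=\gamma c_1+\beta a_0,\qquad \Lambda=\gamma c_0 .
\end{equation}
It\^o's formula and the identity $\beta Z\fu=\nabla Z$ give
\begin{equation}\label{ito}
dZ=(\nu'\Delta+v\nabla^c)Z\,dt+\beta Z\,dB+\beta\big[\nabla^-(Z\hat O_A)+\gamma Z\hat O_F\big]dt .
\end{equation}

Up to $O(\gamma\ell_0^3)$, the observable $O_F$ equals $F-buA+b/2$. By \eqref{uA} and the choice of $b$, the homogenization of the latter and its second derivative both vanish at $\eta=0$. At time $t_1$, the quantities $\Psi$ for $\gamma=0$ and $\gamma=N^{-1/2}$ differ by $O_\prec(N^{-1/3})$. Hence \eqref{ope0} and \eqref{taylor} give a small $\kappa_1>0$ and constants $a_0,c_1=O(1)$, $c_0=O(t_1^{-1/3})$ such that, at $t=t_1$,
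\begin{equation}\label{bg}
\|\hat O_A\|_t\prec N^{-4\kappa_1}t^{-1/4},\qquad \|\hat O_F\|_t\prec N^{-4\kappa_1}t^{-1/2}.
\end{equation}
We fix $\theta$ and $\kappa_1\le\alpha/2$ so small that also $\ell_0^2t_1\le N^{1/16-2\kappa_1}$ and $\ell_0^2t_1^{-1/3}\le N^{-2\kappa_1}$. These two bounds are the Boltzmann--Gibbs principles of first and second order. The next lemma turns them into pathwise estimates.

\begin{lemma}\label{duhamel}
Let $T\le N^{2-c}$. Suppose that $a_0,c_1=O(1)$ and $c_0=O(t_1^{-1/3})$ satisfy \eqref{bg} for $t_1\le t\le T$, with $2\kappa_1$ in place of $4\kappa_1$. Suppose that $\mathbf G(T,N^{-c})$ holds in a frame whose $v$ and $\Lambda$ are within $T^{-1/2}$ and $T^{-3/4}$ of those in \eqref{frame}.

Then, for integers $N^{1/4}\le t\le T$ and in the frame \eqref{frame}, equation \eqref{mild} holds with error $O_\prec(\gamma t^{1/4}N^{-2\kappa_1}z_t(x))$. At these times, the bound in \eqref{G} holds with $r=N^{-2\kappa_1}+\gamma t^{1/4}$.
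\end{lemma}
\begin{proof}
Fix $(t,x)$ and put $z=z_t(x)$. For $s\le t$ and $d=|y-x-v(t-s)|$, the hypotheses and \eqref{unit} give
\begin{equation}\label{zbound}
\log(Z_s(y)/z)\prec\gamma(t^{1/4}+d^{1/2}+\gamma d).
\end{equation}
So in Duhamel's formula for \eqref{ito}, the region $d>\sqrt t\log^2N$ is negligible, and we discard it.

On each interval $[n,n+1]$, freeze the heat kernel and the factor $e^{-\beta\Lambda s}$ at time $n$. After dividing by $\beta z$, this costs
\[
O_\prec\big(\ell_0^2(1+\gamma|\beta\Lambda|t)\big)=O_\prec(t^{1/4}N^{-2\kappa_1}).
\]
Each of the two error terms in \eqref{ito} then takes the form $\sum_{n<t}\Xi_n$, where w.o.p.
\[
\Xi_n=\sum_yk_n(y)\int_n^{n+1}\chi\big(\beta(h_s(y)-\Lambda n-f(x+vt))\big)\,O_s(y)\,ds .
\]
The kernels $k_n$ satisfy
\begin{align*}
\|k_n\|_1&\le C(t-n)^{-1/2},&\|k_n\|_2^2&\le C(t-n)^{-3/2}&&\text{for }O=\hat O_A,\\
\|k_n\|_1&\le\gamma,&\|k_n\|_2^2&\le C\gamma^2(t-n)^{-1/2}&&\text{for }O=\hat O_F .
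\end{align*}
Let $Q_\tau$ be the assumed bound on $\|O\|_\tau$. Write $\E_m$ for the conditional expectation given $\mathcal F_{\max(m,0)}$. By Lemma \ref{extend} and the Markov property, $\E_{n-\tau}\Xi_n\prec\|k_n\|_1Q_\tau$ for $t_1\le\tau\le n$. Decompose
\[
\Xi_n=(\Xi_n-\E_{n-t_1}\Xi_n)+\sum_{\tau=2^it_1,\ i\ge0}(\E_{n-\tau}-\E_{n-2\tau})\Xi_n+\E\Xi_n .
\]

For the first term, the energy estimate shows that the linearized flow has $\ell^2$ operator norm at most $2$ over times $t_1+1$. Gaussian concentration then bounds this term by $O_\prec(t_1^{1/2}\ell_0^2\|k_n\|_2)$. It is a martingale difference along each residue class of $n$ modulo $t_1+1$. So its sum over $n$ is $\prec t_1\ell_0^2(\sum_n\|k_n\|_2^2)^{1/2}\prec t_1\ell_0^2$.

The term at scale $\tau$ vanishes unless $\tau<n$, and it is a martingale difference along each residue class modulo $2\tau$. Its sum is
\[
\prec\tau^{1/2}Q_\tau\Big(\sum_n\|k_n\|_1^2\Big)^{1/2}\prec N^{-2\kappa_1}(t^{1/4}+\gamma t^{1/2}).
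\]
The means sum to $O_\prec\big(t_1\ell_0^2+\sum_{n\ge t_1}\|k_n\|_1Q_n\big)$. All three contributions are $\prec t^{1/4}N^{-2\kappa_1}$, which proves the first claim.

By \eqref{zbound}, $Z/z=1+O_\prec(\gamma t^{1/4})$ in the region that we kept. So the stochastic integral in \eqref{mild} equals $z(\beta X_t(x)+O_\prec(\gamma^2t^{1/2}))$. Expanding the exponentials in $Z_t$ and $G_tZ_0$ to first order proves the second claim.
\end{proof}

\subsection{Proof of Proposition \ref{local}}
Let $\kappa_2=\min(\kappa_1,\kappa\theta)$. Define $T_0=t_1$ and, up to rounding,
\[
r_j=N^{-\kappa_2}+\gamma T_j^{1/4},\qquad L_j=r_j^{-1/5},\qquad T_{j+1}=L_j^2T_j .
\]
Each $T_j$ is at most $N^{2-c_j}$ for some $c_j>0$. For each $c>0$, some $T_j$ with $j$ independent of $N$ exceeds $N^{2-c}$. We show by induction on $j$ that there are constants $a_0,c_0,c_1$ such that \eqref{bg} holds at $T_0,\dots,T_j$, and $\mathbf G(T_j,r_j)$ holds in the frame \eqref{frame}. The case $j=0$ was shown above.

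Assume the claim for $j$. Lemma \ref{extend} gives $\mathbf G(T_{j+1},L_j^2r_j)$, so $(T_j,T_{j+1})$ is a step. By Lemma \ref{contract}, \eqref{bg} holds at $T_{j+1}$ after the constants are changed by amounts
\begin{equation}\label{change}
|\Delta a_0|+|\Delta c_1|\prec N^{-4\kappa_1}T_j^{-1/4},\qquad |\Delta c_0|\prec N^{-4\kappa_1}T_j^{-1/2}.
\end{equation}
Since $\|\fu\|_t\prec t^{-1/4}$, these changes preserve \eqref{bg} at the earlier times $T_i$. By \eqref{markov} and $L_i\le N^{\kappa_1}$, the bounds hold at all times in $[t_1,T_{j+1}]$ with $3\kappa_1$ in place of $4\kappa_1$. By \eqref{change}, the old and new frames are as close as Lemma \ref{duhamel} requires. That lemma, together with Lemma \ref{ew} for $t\le N^{1/4}$, gives $\mathbf G(T_{j+1},r_{j+1})$ in the new frame. This completes the induction.

Finally, fix $j_0$ with $T_{j_0}\ge N^{2-\kappa_1}$, and use the constants of stage $j_0$. By \eqref{change}, they satisfy the hypotheses of Lemma \ref{duhamel} for $T=T_j$ and every $j\ge j_0$. So one frame serves for all $c>0$. Lemma \ref{duhamel} gives \eqref{gauss} and \eqref{mild} at integer times $t\ge N^{1/4}$. At smaller times they follow from Lemma \ref{ew}, since all terms then change by at most $O_\prec(N^{1/16})$ in units of height. Non-integer times follow from \eqref{unit}.\qed

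\section{Proof of Corollary \ref{cor}}\label{s:cor}

Assume $b>0$. We have $w_N(N^\iota,N^{1/2}x)=N^{1/2}\mathfrak f(x)+O(N^\iota)$. So $\mu_N/\mu_N(\T)\to\delta_{x_*}$, and the first claim follows from Theorem \ref{thm}.

For step data, set $M(t)=\int_\R e^{bw(t,y)}dy$. Up to time $N^\iota$, the solutions $w_N$ and $w$ differ negligibly on $|y|\le cN^{1/2}$, and the remaining region carries negligible mass. Thus $N^{1/2}\mu_N(\T)=M(N^\iota)+o(1)$. Integrating by parts,
\[
M'(t)=b\int e^{bw}\big[\cH(w_y)-b\,w_y(\bar A(w_y)-\bar A(0))\big]dy .
\]
The bracket is $O(|w_y|^{2+\alpha})$. Let $D=\max w(t)-w$. By \eqref{grad}, the bracket is at most $C(D/t)^{1+\alpha/2}$ in absolute value.

For $t\ge2$, we have $D\ge c|y|$ when $|y|\ge Ct$, and $\int e^{-bD}dy\ge c$. Splitting the integral at $D=C\log t$ gives $\int e^{-bD}D^{1+\alpha/2}dy\le C(\log t)^2\int e^{-bD}dy$. Hence $|M'|\le Ct^{-1-\alpha/2}(\log t)^2M$, and $\log M(t)$ converges.\qed

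\end{document}
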